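# Large solutions of the Landau equation with the specular reflection boundary condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global bounded solutions of the Landau equation with the Coulomb potential and specular reflection, starting arbitrarily far from equilibrium. The data may be any functions with a Gaussian upper bound and no vacuum, and the Knudsen number must be large in terms of these bounds. The solutions converge uniformly to a Maxwellian. The result holds in every polyhedron, convex or not, and in a generic $C^1$ domain. For data of a given size it holds in an open dense set of $C^1$ domains, and hence in a dense set of smooth ones. The main tools are a De Giorgi estimate and a compactness theorem, both valid up to the wall and uniform in the Knudsen number. Neither uses a bound on the curvature. They reduce the problem to the spatially homogeneous equation, which does not blow up by the theorem of Guillen and Silvestre.

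## 1. Introduction

The Landau equation describes a plasma whose particles undergo many weak Coulomb deflections. When time is measured in collision times, it reads
$$\partial_tF+\kappa\,v\cdot\nabla_xF=Q(F,F)=\nabla_v\cdot\big(A[F]\nabla_vF-b[F]F\big). \tag{1}$$
Here $F(t,x,v)\ge0$, $x\in\Omega\subset\mathbb R^3$, $v\in\mathbb R^3$, and
$$A[F]=\phi*_vF,\qquad \phi(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big),\qquad b[F]=\nabla_v\cdot A[F].$$
Note that $\nabla_v\cdot b[F]=-8\pi F$.

The parameter $\kappa$ is the Knudsen number. Large $\kappa$ is the weakly collisional regime, in which a particle crosses the container many times before it is appreciably deflected. If $F$ solves (1), then $\kappa^{-1}F(t/\kappa,x,v)$ solves (1) with $\kappa=1$. So this is also the regime of small total mass in a fixed container.

### 1.1. Historical remarks on the global theory

Global solutions are available in the following settings.

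- (Spatially homogeneous equation) Bounded solutions are unique [13] and never blow up [15]. They approach a Maxwellian [7].
- (Renormalized equation) Large data have renormalized solutions with a defect measure [21, 27]. These solutions are not known to be bounded.
- (Near a Maxwellian) The periodic problem was solved in [16]. For the weakly collisional regime on the torus, see [9]. Guo, Hwang, Jang and Ouyang [17] opened the theory in bounded domains, for specular reflection; see also [12]. Maxwell, in-flow and non-isothermal walls are treated in [8, 24, 19].
- (Near vacuum) In the whole space, dispersion gives global solutions; see [22] for moderately soft potentials. This mechanism is absent in a closed container.

To our knowledge, all earlier constructions of global bounded solutions for these boundary value problems are perturbations of a Maxwellian. Global regularity for general data is open even without a boundary, and it fails for very hard potentials [4].

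### 1.2. The initial-boundary value problem

#### 1.2.1. Boundary conditions

A *domain* is a bounded connected open set with Lipschitz boundary. Let $n=n_x$ be its outward normal and put $R_xv=v-2(v\cdot n_x)n_x$. A function $h$ on the boundary is *specular* if $h(x,v)=h(x,R_xv)$ almost everywhere. The notation $L^2_{\rm loc}$ refers to bounded times and velocities and, unless stated otherwise, includes the wall.

**Definition 1.** A function $F$ is a *solution* on $[0,T]$ with datum $F_0$ if $0\le F\le C\langle v\rangle^{-8}$, $\nabla_vF\in L^2_{\rm loc}$, and there is a bounded specular function $\gamma F$ such that
$$\int_0^T\!\!\iint\Big[F(\partial_t\varphi+\kappa v\cdot\nabla_x\varphi)-(A[F]\nabla_vF-b[F]F)\cdot\nabla_v\varphi\Big]+\iint F_0\,\varphi(0)=\kappa\int_0^T\!\!\int_{\partial\Omega}\!\int\gamma F\,\varphi\;v\cdot n \tag{2}$$
for all $\varphi\in C^1_c([0,T)\times\mathbb R^6)$.

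#### 1.2.2. First integrals

**Definition 2.** A *first integral* of $\Omega$ is a bounded function $g(x,v)$ with $\nabla_vg\in L^2_{\rm loc}$ that solves $v\cdot\nabla_xg=0$ with a bounded specular trace $\gamma g$. That is,
$$\iint g\,v\cdot\nabla_x\varphi=\int_{\partial\Omega}\int\gamma g\,\varphi\;v\cdot n\qquad\text{for all }\varphi\in C_c^1(\mathbb R^6).$$
The domain is *homogenizing* if every first integral is independent of $x$.

The condition does not require the billiard to be ergodic, because only invariants with a square integrable velocity gradient are counted.

Let $\mathbb G=\mathbb G(\Omega)\subset O(3)$ be the closed group generated by the essential range of $x\mapsto R_x$. For a $C^1$ domain, $\mathbb G=O(3)$. A first integral that is independent of $x$ equals its trace, so it is $\mathbb G$-invariant.

### 1.3. Main theorem and our strategy

For $M\ge2$, let $\mathcal D_M$ be the set of measurable $F_0$ with
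$$M^{-1}\mathbf 1_{|v|\le1/M}\le F_0\le Me^{-|v|^2/M}.$$
Every positive continuous function on $\overline\Omega\times\mathbb R^3$ with Gaussian decay belongs to some $\mathcal D_M$.

Given $F_0$, let $G(t,v)$ solve $\partial_tG=Q(G,G)$ with datum
$$G_0(v)=\frac1{|\Omega|}\int_\Omega\int_{\mathbb G}F_0(x,Ov)\,dO\,dx, \tag{3}$$
where $dO$ is the Haar probability measure. The mean velocity of $G_0$ is fixed by $\mathbb G$. It is therefore orthogonal to almost every normal, and so it vanishes. Let $\mu$ be the centered Maxwellian with the mass and energy of $G_0$.

**Theorem 1 (Main theorem).** *For each $M\ge2$ there is $\Lambda=\Lambda(M)$ with the following property. Let $\Omega$ be a homogenizing domain and let $\varepsilon>0$. There is $\kappa_0=\kappa_0(\Omega,M,\varepsilon)$ such that the following hold for all $\kappa\ge\kappa_0$ and all $F_0\in\mathcal D_M$.*

- *(Existence and bounds) There is a solution $F$ on $[0,\infty)$ with datum $F_0$. It conserves mass and energy, and*
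$$\Lambda^{-1}\mathbf 1_{|v|\le1/\Lambda}\le F\le\Lambda\langle v\rangle^{-8}.$$
- *(Homogenization) $\displaystyle\sup_{t\ge0}\int_t^{t+1}\|F(s)-G(s)\|_{L^1(\Omega\times\mathbb R^3)}\,ds\le\varepsilon$.*
- *(Convergence to equilibrium) $\|F-\mu\|_{L^\infty((t,\infty)\times\Omega\times\mathbb R^3)}\to0$ as $t\to\infty$.*

The second theorem identifies domains to which this applies. As in [17], we describe a domain by a defining function. Fix a large closed cube $K$. Let $\mathcal Z$ be the set of $\zeta\in C^1(K)$ that are positive on $\partial K$, have no critical point on $\{\zeta=0\}$, and for which $\Omega_\zeta=\{\zeta<0\}$ is nonempty and connected. This set is open in $C^1(K)$.

**Theorem 2 (Admissible domains).**

- *(Polyhedra) Every domain whose boundary is a finite union of planar polygons is homogenizing.*
- *(Generic domains) For each $M$ and $\varepsilon$, the conclusions of Theorem 1 hold in $\Omega_\zeta$, with $\kappa_0$ depending on $\zeta$, for all $\zeta$ in an open dense subset of $\mathcal Z$. In particular they hold in a dense set of $C^\infty$ domains. For a residual set of $\zeta$ they hold for all $M$ and $\varepsilon$.*

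Since $M$ is arbitrary, the data can be arbitrarily far from every Maxwellian and from every homogeneous state. They need no regularity and no compatibility condition. Equivalently, for $\kappa=1$, every sufficiently small multiple of a datum in $\mathcal D_M$ has a global solution. The solutions are Hölder continuous in the interior by [14].

The results have the following limits.

- They do not settle the problem for large data at a fixed $\kappa$, and $\kappa_0$ is obtained by compactness.
- They do not cover every domain. In a ball the angular momentum is a first integral, and rotating Maxwellians show that homogenization fails.
- Uniqueness is not addressed, and vacuum is excluded.

The strategy is a continuity argument. Barriers keep the solution bounded for a time independent of $\kappa$ (Section 2). As long as it stays bounded, it is compact as $\kappa\to\infty$, and every limit is a first integral at almost every time (Section 4). In a homogenizing domain the limit must be $G$, which obeys a bound depending only on $M$ (Section 5). An $L^1\to L^\infty$ estimate (Section 3) transfers this bound to $F$. For large times the entropy keeps $F$ close to $\mu$ in $L^1$, and the same estimate applies (Section 6).

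### 1.4. Notations

We write $m(v)=\langle v\rangle^{-8}$ and $B_R=\{|v|<R\}$. A function is *radial* if it depends only on $t$ and $|v|$. Set
$$\mathcal K_N=\{F:\ N^{-1}\mathbf 1_{|v|\le1/N}\le F\le Nm\},\qquad \|F\|_*^2=\iint\langle v\rangle^{-3}|\nabla_vF|^2\,dv\,dx.$$
We fix $M'=M'(M)$ with $\mathcal D_M\subset\mathcal K_{M'}$. For $F\in\mathcal K_N$ we have the standard bounds
$$c_N\langle v\rangle^{-3}I\le A[F]\le C_NI,\qquad |b[F]|\le C_N. \tag{4}$$
The relative entropy is $H(F|\mu)=\iint\big(F\log(F/\mu)-F+\mu\big)$. Functions are extended by zero outside their domain.

Each domain carries a field $e\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ with $\operatorname{ess\,inf}\,e\cdot n>1$, and we fix one. A bounded open Lipschitz set $\Omega'$ is *$\delta$-close* to $\Omega$ if $\partial\Omega'$ lies in the open $\delta$-neighborhood of $\partial\Omega$ and
$$|\Omega'\triangle\Omega|+\big||\partial\Omega'|-|\partial\Omega|\big|<\delta,\qquad \operatorname{ess\,inf}_{\partial\Omega'}e\cdot n>1 .$$
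We write $\Omega_j\to\Omega$ if $\Omega_j$ is $\delta_j$-close to $\Omega$ with $\delta_j\to0$. Reshetnyak's theorem [1, Theorem 2.39] then gives
$$\int_{\partial\Omega_j}\Phi(x,n)\,dS\to\int_{\partial\Omega}\Phi(x,n)\,dS\qquad\text{for every continuous }\Phi. \tag{5}$$

Every domain is such a limit of smooth open sets. One takes suitable regular superlevel sets of $\mathbf 1_\Omega*\eta_r$, where $\eta_r$ is a mollifier [1, Theorem 3.42]. The condition on $e$ persists for small $r$ because $-\nabla(\mathbf 1_\Omega*\eta_r)=\int_{\partial\Omega}\eta_r(\cdot-y)\,n_y\,dS$.

### 1.5. Further difficulties and ideas

The mirror extension of [17] needs curvature bounds, and we need estimates that depend neither on the curvature nor on $\kappa$. We therefore replace it by two other arguments.

**Gain of integrability.** The mass and momentum balances of a truncated solution form a positive tensor whose divergence is a measure. Specular reflection removes the mass flux at the wall, and the field $e$ controls the pressure there. Serre's compensated integrability [25] then provides the gain needed in De Giorgi's iteration.

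**Compactness in time.** The equation alone bounds $\partial_tF$ only by $O(\kappa)$. However, a simultaneous dilation of time and velocity preserves both free transport and specular reflection. This converts regularity in $v$ into regularity in $t$, uniformly in $\kappa$.

Several other ideas are borrowed. The role of $H^1$ first integrals under fast transport comes from [5, 10], and the suppression of blow-up by mixing from [20]. Comparison with a homogeneous solution goes back to [2]. The barriers follow [26, 18], and the kinetic De Giorgi scheme follows [14]. Multipliers like $e\cdot v$ appear in [23, 8].

## 2. Linear problem and local existence

In Sections 2 and 3, $\Omega$ is a smooth bounded open set, not necessarily connected, and $\kappa\ge1$.

### 2.1. Known results

We use three standard facts. For (a) and (b) see [23, 28, 8], and for (c) see [6].

**(a) Chain rule.** Suppose that $u$ is bounded, $\nabla_vu\in L^2_{\rm loc}$, and $(\partial_t+\kappa v\cdot\nabla_x)u=\nabla_v\cdot J+S$ with $J,S\in L^2_{\rm loc}$. Then $u\in C_tL^2_{\rm loc}$ and $u$ has a bounded trace $\gamma u$. For $\beta\in C^2$ or $\beta(u)=u_+^2$, the function $\beta(u)$ has trace $\beta(\gamma u)$, and
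$$(\partial_t+\kappa v\cdot\nabla_x)\beta(u)=\nabla_v\cdot(\beta'(u)J)-\beta''(u)J\cdot\nabla_vu+\beta'(u)S .$$

**(b) Linear existence.** Let $A,B,c$ be bounded and measurable, with $A$ symmetric and uniformly elliptic. For data in $L^2\cap L^\infty$, the equation
$$(\partial_t+\kappa v\cdot\nabla_x)u=\nabla_v\cdot(A\nabla_vu)+B\cdot\nabla_vu+cu$$
has a bounded solution with $\nabla_vu\in L^2$ and a specular trace.

**(c) Interior compactness.** Suppose that $u_j$ is locally bounded in $L^2_{t,x}H^1_v$ and that $(\partial_t+\kappa v\cdot\nabla_x)u_j$ is locally bounded in $L^2_{t,x}H^{-1}_v$, with $\kappa$ fixed. Then $u_j$ is relatively compact in $L^2$ on interior compact sets.

### 2.2. Barriers

Let $0\le g\le N'm$ and $0\le h\le1$. Put $A=A[g]+hI$ and $b=b[g]$. Let $F$ be a bounded solution, with $\nabla_vF\in L^2_{\rm loc}$ and a specular trace, of
$$(\partial_t+\kappa v\cdot\nabla_x)F=\nabla_v\cdot(A\nabla_vF-bF). \tag{6}$$
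This includes solutions of (1), by taking $g=F$ and $h=0$.

For a radial $\psi$ with bounded derivatives, put
$$u=\pm(F-\psi),\qquad \mathcal L\psi=A:D^2_v\psi+8\pi g\psi-\partial_t\psi .$$
The trace of $u$ is specular. By (a),
$$(\partial_t+\kappa v\cdot\nabla_x)\beta(u)=\nabla_v\cdot(A\nabla_v\beta(u))-b\cdot\nabla_v\beta(u)-\beta''A\nabla_vu\cdot\nabla_vu+\beta'\,(8\pi gu\pm\mathcal L\psi). \tag{7}$$
When we test (7) with a radial weight $\omega$, the wall term vanishes by symmetry. We obtain
$$\begin{aligned}\frac d{dt}\iint\beta(u)\omega+\iint\omega\beta''A\nabla_vu\cdot\nabla_vu={}&\iint\beta(u)\big(\partial_t\omega+A:D^2\omega+2b\cdot\nabla\omega-8\pi g\omega\big)\\&+\iint\omega\beta'\,(8\pi gu\pm\mathcal L\psi).\end{aligned} \tag{8}$$
This holds for weights with compact support in $v$. The other weights used below are obtained by radial truncation.

**Lemma 3 (Comparison).** *If $u\le0$ initially and $\pm\mathcal L\psi\le0$ on $\{u>0\}$, then $u\le0$ at all later times.*

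*Proof.* Take $\beta(u)=u_+^2$ and $\omega=\langle v\rangle^{-4}$ in (8), and apply Gronwall's inequality. ∎

**Lemma 4 (Barriers).**

1. *There is $\tau=\tau(N,N')\in(0,1]$ such that $F(0)\in\mathcal K_N$ implies $F\in\mathcal K_{2N}$ on $[0,\tau]$.*
2. *For each $\Lambda$ there is $R=R(\Lambda)$ with the following property. Let $F\in\mathcal K_\Lambda$ solve (1) on $[0,T]$. If $F\le Nm$ at $t=0$, and for $|v|\le R$ at all times, then $F\le Nm$ everywhere.*

*Proof.* (1) Lemma 3 with $\psi=0$ gives $F\ge0$. For large $C=C(N,N')$, the function $\psi=Ne^{Ct}m$ satisfies $\mathcal L\psi\le0$, so it is an upper barrier.

Let $\chi$ be a radial cutoff supported in $B_1$ and equal to $1$ on $B_{1/2}$. The function $\psi=N^{-1}\chi(Nv)-Ct$ satisfies $\mathcal L\psi\ge0$ wherever $\psi>0$, so it is a lower barrier. The claim follows for small $\tau$.

(2) Let $r=|v|\ge1$ and $\hat v=v/r$. The lower bound on $F$ gives $\operatorname{tr}A\ge c/r$. Also
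$$A\hat v\cdot\hat v=\int\frac{|\hat v\times v_*|^2}{|v-v_*|^3}F(v_*)\,dv_*\le Cr^{-3}.$$
Indeed, the region $|v-v_*|\ge r/2$ contributes at most $Cr^{-3}\int|v_*|^2F$. On the remaining region the kernel is at most $|v-v_*|^{-1}$ and $F\le Cr^{-8}$.

Since $D^2m=\langle v\rangle^{-2}m\,\big(-8I+80\langle v\rangle^{-2}v\otimes v\big)$, we find
$$\mathcal Lm\le\big(-cr^{-3}+Cr^{-5}+Cr^{-8}\big)m\le0\qquad\text{for } r\ge R(\Lambda).$$
Now apply Lemma 3 with $\psi=Nm$. ∎

### 2.3. Local existence and conservation laws

Taking $\beta(u)=u^2$, $\psi=0$ and $\omega=1$ in (8), and using (4), we get
$$\int_s^t\|F\|_*^2\le C_\Lambda|\Omega|(1+t-s)\qquad\text{if }F,g\in\mathcal K_\Lambda. \tag{9}$$

**Lemma 5 (Local existence).** *If $F_0\in\mathcal K_N$, then (1) has a solution in $\mathcal K_{2N}$ on $[0,\tau(N,2N)]$.*

*Proof.* For $h>0$, solve (6) by (b) on successive intervals of length $h$. Take $g(t)=F^h(t-h)$ for $t\ge h$ and $g=F_0$ for $t<h$. Lemma 4 and induction give $F^h\in\mathcal K_{2N}$ on $[0,\tau(N,2N)]$.

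By (9) and (c), a subsequence converges in $L^1$ as $h\to0$. The coefficients then converge strongly, while the gradients and traces converge weakly. The limit satisfies (2). ∎

Let $F\in\mathcal K_\Lambda$ solve (1). Testing (2) with radial truncations of $1$ and $|v|^2$ shows that mass and energy are conserved.

Next apply (8) with $\beta_s'(F)=1+\log(F+s)$ and $\beta_s(0)=0$, and let $s\downarrow0$. The bound $|\beta_s(F)|\le C\langle v\rangle^{-7}$ justifies the limit. For every centered Maxwellian $\mu$ we obtain
$$H(F(t_2)|\mu)+\int_{t_1}^{t_2}\!\!\int_\Omega D(F)=H(F(t_1)|\mu), \tag{10}$$
where
$$D(F)=4\int A[F]\nabla_v\sqrt F\cdot\nabla_v\sqrt F\,dv-8\pi\int F^2\,dv=2\iint\Big|\phi(v-v_*)^{1/2}(\nabla_v-\nabla_{v_*})\sqrt{FF_*}\Big|^2dv\,dv_* .$$
The first expression shows that the integral of $D$ is lower semicontinuous under $L^1$ convergence in $\mathcal K_\Lambda$. The second shows that $D\ge0$. Equality holds only for Maxwellians [21].

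## 3. The $L^1\to L^\infty$ estimate, uniformly in $\kappa$

We use Serre's inequality [25] in dimension four. Let $\sigma$ be a compactly supported integrable field of positive semidefinite symmetric $4\times4$ matrices on $\mathbb R^4$. If its row-wise divergence is a finite measure, then
$$\int(\det\sigma)^{1/3}\le C\,\|\operatorname{Div}\sigma\|_{\mathcal M}^{4/3}. \tag{11}$$

We also need the following bound for bounded measurable sets $E\subset\mathbb R^3$:
$$\det\int_E(1,v)\otimes(1,v)\,dv\ge c\,|E|^6. \tag{12}$$
Both sides are invariant under volume preserving affine maps. So we may assume that $E$ is centered and has scalar covariance. The determinant is then $|E|\big(\frac13\int_E|v|^2\big)^3$, and $\int_E|v|^2\ge c|E|^{5/3}$. This proves (12).

**Proposition 6.** *Let $\Lambda,R,\eta>0$, let $\tau\in(0,1]$, and let $\psi=\psi(|v|)\in C_b^2(\mathbb R^3)$. There is $\varepsilon_*>0$, depending only on these quantities and on $\|e\|_{C^1}$, with the following property. Suppose that $\Omega$ is smooth, $e\cdot n\ge1$ on $\partial\Omega$, $\kappa\ge1$, and $F\in\mathcal K_\Lambda$ is a solution on $[T-\tau,T]$. If $u=\pm(F-\psi)$ satisfies*
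$$\int_{T-\tau}^T\int_\Omega\int_{B_{2R}}u_+\le\varepsilon_*,$$
*then $u\le\eta$ on $(T-\tau/2,T)\times\Omega\times B_R$.*

*Proof.* For $j\ge1$ set
$$k_j=\eta(1-2^{-j}),\qquad Q_j=(T-\tau/2-2^{-j}\tau,\,T)\times\Omega\times B_{R+2^{1-j}R},\qquad U_j=|\{u>k_j\}\cap Q_j|.$$
Then $U_1\le2\varepsilon_*/\eta$. Choose a radial cutoff $\chi$ that equals $1$ on $Q_{j+1}$, vanishes outside $Q_j$ for $t<T$, and has first and second derivatives bounded by $C4^j$. Put
$$w=(u-k_j)_+,\qquad W=\chi^2w^2,\qquad \mathcal E=4^jU_j .$$

**Step 1. Energy estimate.** Apply (8) with $\omega=\chi^2$ and with $\psi\pm k_j$ in place of $\psi$. The functions $w$ and $\mathcal L(\psi\pm k_j)$ are bounded, and $A\ge cI$ on $B_{2R}$. Hence
$$\sup_t\iint W+\iiint\big(\chi^2|\nabla_vw|^2+|\nabla_v(\chi w)|^2\big)\le C\mathcal E. \tag{13}$$
Multiply (7) by $\chi^2$. Using (13) and the Cauchy–Schwarz inequality, we obtain
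$$(\partial_t+\kappa v\cdot\nabla_x)W=\nabla_v\cdot J+S,\qquad\|J\|_{L^1}+\|S\|_{L^1}\le C\mathcal E. \tag{14}$$
Here $J=\chi^2A\nabla_vw^2$, and both $J$ and $S$ are supported in $|v|\le2R$.

**Step 2. Compensated integrability.** Use the fast time $s=\kappa t$ and define
$$\sigma(s,x)=\int(1,v)\otimes(1,v)\,W\,dv.$$
Let $I$ be an interval of $s$-length at most one, and put $\sigma_I=\sigma\mathbf 1_{I\times\Omega}$. The divergence of $\sigma_I$ in $(s,x)$ has three parts.

- The interior part is $\kappa^{-1}\big(\int S\,dv,\ \int(vS-J)\,dv\big)$. Since $ds=\kappa\,dt$, its mass is at most $C\mathcal E$ by (14).
- The part carried by the two ends of $I$ has mass at most $C\mathcal E$ by (13).
- Since $\gamma W$ is specular, the part carried by the wall is $-(0,p\,n)\,dS\,ds$, where $p=\int\gamma W\,(v\cdot n)^2dv\ge0$.

Test $\operatorname{Div}\sigma_I$ with the field $(0,e(x))$. Since $e\cdot n\ge1$ and $|I|\le1$, this gives
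$$\int_I\int_{\partial\Omega}p\le C\mathcal E+C\int_I\int_\Omega|\sigma|\le C\mathcal E .$$
Thus $\|\operatorname{Div}\sigma_I\|_{\mathcal M}\le C\mathcal E$.

The whole time range is covered by at most $2\kappa$ intervals $I$. Apply (11) on each of them and return to the variable $t$. The factors of $\kappa$ cancel, and we get
$$\iint(\det\sigma)^{1/3}\,dx\,dt\le C\mathcal E^{4/3}. \tag{15}$$

**Step 3. Iteration.** Let $E(t,x)$ be the velocity section of $\{u>k_{j+1}\}\cap Q_{j+1}$. On this set, $\chi w\ge\theta:=\eta2^{-j-1}$. By (12) and (15),
$$\iint|E|^2\,dx\,dt\le C(\mathcal E/\theta^2)^{4/3}.$$
By (13) and the Sobolev inequality in $v$,
$$\iint|E|^{1/3}\,dx\,dt\le C\mathcal E/\theta^2 .$$
Hölder's inequality now gives
$$U_{j+1}=\iint|E|\le\Big(\iint|E|^2\Big)^{2/5}\Big(\iint|E|^{1/3}\Big)^{3/5}\le C(\mathcal E/\theta^2)^{17/15}\le C^jU_j^{17/15}.$$
Hence $U_j\to0$ if $\varepsilon_*$ is small enough. ∎

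## 4. Compactness, uniformly in $\kappa$

### 4.1. Regularity in time

**Lemma 7.** *Let $\Omega$ be smooth and let $F\in\mathcal K_\Lambda$ be a solution on $[0,T]$. For $0<h\le1/8$,*
$$\int_h^T\|F(t)-F(t-h)\|^2_{L^2(\Omega\times B_R)}\,dt\le Ch^{2/3},$$
*where $C$ depends only on $\Lambda$, $R$, $T$ and an upper bound for $|\Omega|$.*

*Proof.* Put $\ell=h^{2/3}\ge2h$ and $\lambda=\ell/(\ell-h)$. Then $0<\lambda-1\le2h/\ell\le1$. Fix $t\ge\ell$, set $t_0=t-\ell$, and define
$$F^\lambda(s,x,v)=F\big(t_0+(s-t_0)/\lambda,\ x,\ \lambda v\big),\qquad t_0\le s\le t .$$
Its trace is specular. With $J=A[F]\nabla_vF-b[F]F$, it satisfies
$$(\partial_s+\kappa v\cdot\nabla_x)F^\lambda=\lambda^{-2}\,\nabla_v\cdot\big[J(t_0+(s-t_0)/\lambda,x,\lambda v)\big].$$
So $F^\lambda$ and $F$ are transported by the same operator.

Apply the chain rule to $(F^\lambda-F)^2$ and test with $\chi^2$, where $\chi(v)$ is a radial cutoff equal to $1$ on $B_R$. The transport term drops out, and
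$$\|\chi(F^\lambda-F)(t)\|_2^2\le\|\chi(F^\lambda-F)(t_0)\|_2^2+C\int_{t_0}^t(1+\|F\|_*^2).$$
We have $F^\lambda(t_0,x,v)=F(t_0,x,\lambda v)$ and $F^\lambda(t,x,v)=F(t-h,x,\lambda v)$. Moreover,
$$\|\chi\,(F(s,x,\lambda v)-F(s,x,v))\|_2\le C(\lambda-1)\|F(s)\|_* .$$
Combining these gives
$$\|\chi(F(t)-F(t-h))\|_2^2\le C\frac{h^2}{\ell^2}\big(\|F(t-\ell)\|_*^2+\|F(t-h)\|_*^2\big)+C\int_{t-\ell}^t(1+\|F\|_*^2).$$
Integrate over $t\ge\ell$ and use (9). The times $t<\ell$ contribute at most $C\ell$. The total is at most $C(h^2/\ell^2+\ell)=Ch^{2/3}$. ∎

### 4.2. Passing to the limit

**Proposition 8.** *Let $\Omega$ be a domain and let $\Omega_j\to\Omega$ be smooth. Let $F_j\in\mathcal K_\Lambda$ be solutions on $[0,T]$ in $\Omega_j$, with Knudsen numbers $\kappa_j\ge1$. Along a subsequence, $F_j\to F$ in $L^1$ and $\nabla_vF_j\rightharpoonup\nabla_vF$ in $L^2_{\rm loc}$. Moreover:*

1. *If $\kappa_j=\kappa$, then $F$ is a solution in $\Omega$ whose datum is the weak limit of $F_j(0)$.*
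2. *If $\kappa_j\to\infty$, then $F(t)$ is a first integral of $\Omega$ for almost every $t$.*

*Proof.* Let $u_j$ be the mollification of $F_j$ in time at a fixed scale. Since
$$v\cdot\nabla_xF_j=\kappa_j^{-1}\big(Q(F_j,F_j)-\partial_tF_j\big),$$
the functions $(\partial_t+v\cdot\nabla_x)u_j$ are bounded in $L^2_{t,x}H^{-1}_v$ on compact subsets of $(0,T)\times\Omega\times\mathbb R^3$. By (9) and (c), the sequence $u_j$ is compact there.

By Lemma 7, $u_j-F_j$ tends to zero with the mollification scale, uniformly in $j$. Together with $F_j\le\Lambda m$, this gives compactness in $L^1$. Consequently $A[F_j]$ and $b[F_j]$ converge strongly in $L^2_{\rm loc}$. The gradients converge weakly by (9).

It remains to treat the traces. Regard $\gamma F_j\,dt\,dS\,dv$ as a measure in the variables $(t,x,n,v)$, with $n\in\mathbb S^2$. By (5), any weak limit is dominated by $\Lambda\,dt\,dS\,dv$ on $\partial\Omega$, carried by the set $n=n_x$. So the limit has a bounded density.

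Each of these measures is invariant under the continuous map $v\mapsto v-2(v\cdot n)n$. Hence the limit density is specular.

We can now pass to the limit in (2), which proves (1). For (2), divide the weak formulation by $\kappa_j$ before passing to the limit, and use a countable dense family of test functions. ∎

## 5. The spatially homogeneous equation

We use the following results on $\partial_tG=Q(G,G)$.

- **Guillen–Silvestre [15].** A nonnegative datum bounded by a Maxwellian has a global solution. It is bounded on bounded time intervals, and it is smooth, positive and Schwartz for $t>0$. Its Fisher information $\int|\nabla G|^2/G$ is nonincreasing.
- **Fournier [13].** Bounded nonnegative weak solutions with bounded energy are unique.
- **Carrapatoso–Desvillettes–He [7].** Let $\mu_G$ be the Maxwellian with the mass, momentum and energy of $G$. For each $p$, we have $H(G(t)|\mu_G)\le C_p(1+t)^{-p}$. The constant depends only on these conserved quantities, the initial entropy and one sufficiently high initial moment.

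**Proposition 9.** *There is $M_1=M_1(M)\ge M'$ such that $G(t)\in\mathcal K_{M_1}$ for all $t\ge0$, whenever $G_0\in\mathcal D_M$ is independent of $x$. If such data $G_{0,j}$ converge weakly to $G_0$, then*
$$\sup_{t\ge0}\int_t^{t+1}\|G_j-G\|_{L^1}\to0 .$$

*Proof.* All constants depend only on $M$ and on the order of the moments involved.

**Step 1. Fisher information.** The arguments of Section 2 also apply without the variable $x$. By uniqueness, $G\in\mathcal K_{2M'}$ on an interval $[0,\tau]$ with $\tau=\tau(M)$.

On this interval use (8) with the functions $\beta_s$ of Section 2.3 and with $\omega=\langle v\rangle^3$. Since $|\beta_s(G)|\le C\langle v\rangle^{-7}$, both $\int\beta_s(G)\omega$ and the right side of (8) are bounded. By (4),
$$\int_0^\tau\!\!\int\frac{|\nabla G|^2}{G}\le C.$$
By monotonicity, the Fisher information is bounded for $t\ge\tau/2$. The Sobolev inequality and the short-time bound then give $\|G(t)\|_{L^3}\le C$ for all $t\ge0$. It follows that
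$$\big\||v|^{-1}*G\big\|_{L^\infty}+\|b[G]\|_{L^6}\le C .$$
The bounds on mass, energy and entropy give $A[G]\ge c\langle v\rangle^{-3}I$ [26].

**Step 2. Moments.** For $l\ge2$, the symmetrized weak formulation yields
$$\frac d{dt}\int\langle v\rangle^lG\le C\iint\frac{\langle v\rangle^{l-2}+\langle v_*\rangle^{l-2}}{|v-v_*|}\,GG_*\le C\int\langle v\rangle^{l-2}G .$$
By induction, $\int\langle v\rangle^{2k}G\le C(1+t)^k$ for every integer $k\ge0$. Therefore
$$\int\langle v\rangle^k|G-\mu_G|\le C\,\|G-\mu_G\|_{L^1}^{1/2}(1+t)^{k/2}.$$
The right side is bounded, by Pinsker's inequality and the entropy decay. So all moments are bounded uniformly in time.

**Step 3. Pointwise bounds.** Let $t\ge\tau$. On $(t-\tau/2,t)\times B_1(v)$, the equation $\partial_tG=\nabla\cdot(A\nabla G-bG)$ has ellipticity constant $c\langle v\rangle^{-3}$. Its drift is bounded in $L^\infty_tL^6_v$, which is subcritical. The local maximum estimate [3] gives
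$$G(t,v)\le C\langle v\rangle^{q}\sup_{t-\tau/2<s<t}\|G(s)\|_{L^2(B_1(v))}$$
for an absolute exponent $q$. The constant is polynomial in $\langle v\rangle$ because each step of Moser's iteration costs a power of the ellipticity constant, and these powers are summable.

Now $\|G\|_{L^2}\le\|G\|_{L^1}^{1/4}\|G\|_{L^3}^{3/4}$ on $B_1(v)$. Step 2 therefore gives $G\le Cm$.

A fixed ball always contains half of the mass. The parabolic Harnack inequality [3] then gives $G(t)\ge c$ on $B_1$. This proves the first assertion.

**Step 4. Continuity.** On bounded time intervals, $G_j$ is compact in $L^1$ by (9) and the Aubin–Lions lemma. Its limit is $G$ by uniqueness. For large times, use the uniform entropy decay and the convergence $\mu_{G_j}\to\mu_G$. ∎

## 6. Proof of Theorem 1

Set $\Lambda=4M_1$. Fix a homogenizing domain $\Omega$ and put $\mathbb G=\mathbb G(\Omega)$. For a nearby set $\Omega'$, define
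$$d(\Omega')=\int_{\partial\Omega'}\operatorname{dist}(R_x,\mathbb G)\,dS .$$
By (5), $d(\Omega')\to0$ as $\Omega'\to\Omega$. If $\mathbb G=O(3)$, then $d\equiv0$. For data on $\Omega'$, we define $G$ by (3), averaging over $\Omega'$ and over this group $\mathbb G$.

### 6.1. The a priori estimate

**Proposition 10.** *Given $M$ and $\varepsilon$, there is $\delta\in(0,1)$ with the following property. Let $\Omega'$ be smooth and $\delta$-close to $\Omega$, and suppose that $\kappa\ge1/\delta$ and $\kappa\,d(\Omega')\le\delta$. Let $F\in\mathcal K_\Lambda$ be a solution in $\Omega'$ on $[0,T]$ with datum in $\mathcal D_M$. Then*
$$\sup_{0\le t\le T}\int_t^{\min(t+1,T)}\|F-G\|_{L^1(\Omega'\times\mathbb R^3)}\le\varepsilon, \tag{16}$$
*and $F\in\mathcal K_{2M_1}$ on $[0,T]$.*

*Proof.* We first prove (16) by contradiction. Suppose it fails for solutions $F_j$ on $[0,T_j]$, with
$$\Omega_j\to\Omega,\qquad \kappa_j\to\infty,\qquad \kappa_j\,d(\Omega_j)\to0.$$
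We may assume that $T_j\to T_\infty\in[0,\infty]$ and that the averaged data converge weakly to some $G_0\in\mathcal D_M$. Let $G$ be the corresponding homogeneous solution. By Proposition 9, it suffices to show that the left side of (16), formed with $F_j$ and this $G$, tends to zero along a subsequence.

**Step 1. Bounded times.** Let $T<T_\infty$. By Proposition 8, a subsequence of $F_j$ converges in $L^1$ on $[0,T]$. The limit $g$ is a first integral at almost every time. Since $\Omega$ is homogenizing, $g=g(t,v)$, and $g$ is $\mathbb G$-invariant.

Take in (2) a $\mathbb G$-invariant test function $\varphi(t,v)$. Because $\gamma F_j$ is specular, the wall term equals
$$\frac{\kappa_j}2\int\!\!\int_{\partial\Omega_j}\!\int\gamma F_j\,\big(\varphi(t,v)-\varphi(t,R_xv)\big)\,v\cdot n=O\big(\kappa_j\,d(\Omega_j)\big).$$
This tends to zero. So $g$ solves the homogeneous equation with datum $G_0$, when tested against invariant functions.

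The operator $Q$ commutes with $O(3)$, and $g$ and $G_0$ are invariant. The same weak formulation therefore holds for all test functions. By uniqueness, $g=G$.

If $T_\infty<\infty$, this convergence and the bound $F_j\le\Lambda m$ already give the contradiction.

**Step 2. Large times.** Suppose that $T_\infty=\infty$. The Maxwellian $\mu=\mu_G$ is centered. Given $\theta>0$, choose $t_1$ such that $H(G(t_1)|\mu)<\theta$ and such that $F_j(t_1)\to G(t_1)$ almost everywhere along a subsequence.

Dominated convergence and (10) give
$$H(F_j(t)|\mu)\le H(F_j(t_1)|\mu)\le2|\Omega|\theta\qquad\text{for }t_1\le t\le T_j$$
and large $j$. By Pinsker's inequality, both $F_j(t)$ and $G(t)$ are within $C\sqrt\theta$ of $\mu$ in $L^1$ for these times. Together with Step 1, this contradicts the failure of (16).

**Step 3. Improvement of the bounds.** By Lemma 4(1), $F\in\mathcal K_{2M'}\subset\mathcal K_{2M_1}$ up to the time $\tau=\tau(M',\Lambda)$. Let $R=R(\Lambda)$ be as in Lemma 4(2). Since $G\in\mathcal K_{M_1}$, we have
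$$(F-M_1m)_+\le|F-G|,\qquad (M_1^{-1}-F)_+\le|F-G|\quad\text{for }|v|\le1/M_1 .$$
We have proved (16) for arbitrary $\varepsilon$. After decreasing $\delta$, we may therefore apply Proposition 6 to both functions on every time interval of length $\tau$. For $t\ge\tau/2$ this gives
$$F\le2M_1m\quad\text{on }B_R,\qquad F\ge\frac1{2M_1}\quad\text{on }B_{1/(2M_1)} .$$
Lemma 4(2) extends the upper bound to all velocities. ∎

### 6.2. Conclusion of the proof

Put $\kappa_0=1/\delta$ and fix $\kappa\ge\kappa_0$. For use in Section 7, we prove the conclusions in a domain $\Omega'$ in two cases:

- $\Omega'=\Omega$;
- $\mathbb G=O(3)$, and $\Omega'$ is any domain that is $\delta$-close to $\Omega$.

We first decrease $\delta$ so that no nonzero rigid field $r(x)=a+\xi\times x$ is tangent to $\partial\Omega'$. To see that this is possible, suppose it is not. By normalization and (5), some nonzero rigid field $r$ is then tangent to $\partial\Omega$. This field is not constant. So $\chi(|v|)\,r(x)\cdot v$, with $\chi$ a cutoff, is a first integral that depends on $x$, which is a contradiction.

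**Step 1. Global existence.** Extend $F_0$ to all $x\in\mathbb R^3$ within the class $\mathcal D_M$. Choose smooth sets $\Omega_i\to\Omega'$, using the same field $e$. For large $i$, Proposition 10 applies in $\Omega_i$.

Lemma 5 extends any solution that lies in $\mathcal K_{2M_1}$ by the fixed time $\tau(2M_1,4M_1)$, and the extension lies in $\mathcal K_\Lambda$. Proposition 10 then returns it to $\mathcal K_{2M_1}$. Repeating this gives global solutions $F_i$ in $\Omega_i$.

By Proposition 8(1), a subsequence converges to a global solution $F\in\mathcal K_\Lambda$ in $\Omega'$. The conservation laws and (9) pass to the limit. So does (16), by Proposition 9. Finally, (10) and lower semicontinuity give
$$\int_0^\infty\int_{\Omega'}D(F)<\infty .$$

**Step 2. Convergence in $L^1$.** Let $t_k\to\infty$. By (9) and (c), a subsequence of $F(t_k+\cdot)$ converges in $L^1$ on bounded time intervals. The limit $F_\infty\in\mathcal K_\Lambda$ is a solution for all $t\in\mathbb R$, and $D(F_\infty)=0$. Hence
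$$\log F_\infty=a+r\cdot v+c|v|^2 ,$$
where $a,r,c$ are functions of $(t,x)$. They are bounded because $F_\infty\in\mathcal K_\Lambda$.

The collision term vanishes, so $\log F_\infty$ solves the free transport equation. As in [11], comparing powers of $v$ gives
$$\nabla c=0,\qquad \partial_tc\,I+\kappa\operatorname{sym}\nabla r=0,\qquad \partial_tr+\kappa\nabla a=0,\qquad \partial_ta=0 .$$
The last two equations show that $r$ is affine in $t$. Since it is bounded, it is independent of $t$, and $a$ is constant. The first two equations then show that $c$ is affine in $t$, hence constant, and that $r$ is a rigid field.

The specular condition makes $r$ tangent to the wall, so $r=0$. Conservation of mass and energy gives $F_\infty=\mu$. Therefore
$$\int_{t-1}^t\|F-\mu\|_{L^1}\to0\qquad\text{as }t\to\infty .$$

**Step 3. Uniform convergence.** Fix $R$ and $\eta$. For each large $t$, Step 2 shows that $\pm(F_i-\mu)$ satisfy the hypothesis of Proposition 6 on $[t-1,t]$ once $i$ is large. Letting $i\to\infty$, we obtain
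$$|F-\mu|\le\eta\qquad\text{on }(t-\tfrac12,t)\times\Omega'\times B_R .$$
The bound $F\le\Lambda m$ controls the remaining velocities. This proves Theorem 1. ∎

## 7. Proof of Theorem 2

### 7.1. Polyhedra

Let $g$ be a first integral of a polyhedral domain.

**Step 1. Reflection.** Let $B$ be a small ball, either contained in $\Omega$ or centered at an interior point of a face. In the second case, extend $g$ to the other half of $B$ by reflecting both $x$ and $v$ across the face. The boundary terms cancel because $\gamma g$ is specular.

In both cases, $v\cdot\nabla_xg=0$ in $B\times\mathbb R^3$, and $Z=\nabla_vg$ is locally square integrable.

**Step 2. A monotone quantity.** Locally we have $g(x+sv,v)=g(x,v)$ for small $s$. Differentiating in $v$ gives
$$s\,(\nabla_xg)(x+sv,v)=Z(x,v)-Z(x+sv,v).$$
So $P=\nabla_xg$ is locally square integrable as well. Moreover, $v\cdot\nabla_xP=0$ and $v\cdot\nabla_xZ=-P$. Along almost every line, $P$ is therefore constant and $Z$ is affine. The bounded function $Y=\arctan(P\cdot Z)$ satisfies
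$$v\cdot\nabla_xY=-\frac{|P|^2}{1+(P\cdot Z)^2}.$$

**Step 3. Integration.** Under the reflection across a face, $P$ and $Z$ transform by the same orthogonal matrix. Hence $Y$ is even. Let $\chi(v)\ge0$ be a radial cutoff. Test the last equation with $\chi$ times the even extension of a function of $x$, and use a partition of unity. We obtain
$$\int_\Omega\int\frac{|P|^2}{1+(P\cdot Z)^2}\,\varphi\,\chi=\int_\Omega\int Y\,\chi\;v\cdot\nabla\varphi$$
for every $\varphi\in C_c^1(\mathbb R^3)$ that vanishes near the edges.

Choose $\varphi\ge0$ vanishing within distance $r$ of the edges and equal to $1$ on $\Omega$ beyond distance $2r$. We can arrange that $\int_\Omega|\nabla\varphi|\le Cr$. Since $Y$ is bounded, the right side tends to zero as $r\to0$. By Fatou's lemma, $P=0$. As $\Omega$ is connected, $g$ is independent of $x$.

### 7.2. Generic domains

Fix $M$, $\varepsilon$ and $\zeta\in\mathcal Z$. Choose $e$ with $e\cdot n>2$ on $\partial\Omega_\zeta$.

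**Step 1. A nearby polyhedron with $\mathbb G=O(3)$.** Interpolate $\zeta$ affinely on a fine regular simplicial mesh. Add a small constant so that the resulting function $\zeta'$ vanishes at no vertex. Then $\zeta'$ is as close to $\zeta$ as we wish in $W^{1,\infty}$. The set $\Omega=\{\zeta'<0\}$ is a polyhedral domain with $\operatorname{ess\,inf}\,e\cdot n>1$.

The Gauss map of $\partial\Omega_\zeta$ is onto. So the face normals of $\Omega$ become arbitrarily dense in $\mathbb S^2$ as the mesh is refined.

The closed group $\{\pm O:O\in\mathbb G(\Omega)\}\cap SO(3)$ contains the half-turns about all these normals. A proper closed subgroup of $SO(3)$ either has at most $60$ elements or preserves a line. In the second case, every normal would be parallel or orthogonal to that line. Both cases are excluded for a fine mesh. Hence this group is $SO(3)$, and $\mathbb G(\Omega)=O(3)$.

**Step 2. Rounding the edges.** By Section 7.1, $\Omega$ is homogenizing. By Section 6.2, there is $\delta>0$ such that the conclusions of Theorem 1 hold in every domain that is $\delta$-close to $\Omega$.

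Mollify $\zeta'$ at scale $r$ with an even kernel, and call the result $\zeta_r$. For small $r$, the function $\zeta_r$ belongs to $\mathcal Z$ and is close to $\zeta$ in $C^1$.

An even mollifier preserves affine functions. So $\partial\Omega_{\zeta_r}$ and $\partial\Omega$ coincide outside a $Cr$-neighborhood of finitely many segments. Inside that neighborhood, both surfaces are uniformly Lipschitz graphs of area $O(r)$. Thus $\Omega_{\zeta_r}$ is $\delta$-close to $\Omega$ for small $r$.

Being $\delta$-close to $\Omega$ is an open condition in $\mathcal Z$. Every neighborhood of $\zeta$ therefore contains a nonempty open set on which the conclusions hold. The union of these sets is open and dense. Intersecting over integer values of $M$ and $1/\varepsilon$ gives the residual set. ∎
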